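\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\CH}{\widehat{\rm CH}{}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\eps}{\varepsilon}
\newcommand{\hu}{\hat u}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\begin{document}

\begin{center}
{\Large\bf Proof of the Arithmetic Standard Conjectures\\[3pt]
for Torus Actions with Finitely Many Fixed Points}

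\bigskip
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
\noindent
Kresch and Tamvakis used bounds on Racah polynomials to verify the arithmetic
standard conjectures of Gillet and Soul\'e for the Grassmannian of lines. We
prove these conjectures for a class of schemes that includes all flag schemes,
all smooth projective toric schemes, and the Hilbert schemes of points in the
projective plane.

\medskip\noindent
{\bf Theorem}: Let $X$ be a smooth projective scheme over $\Z$ on which $\Gm$
acts with finitely many fixed points. Then the arithmetic hard Lefschetz and
Hodge index conjectures hold on $X$, in every codimension, for every
arithmetically ample hermitian line bundle whose metric is invariant under the
unit circle.

\medskip\noindent
The proof combines a concavity property of the arithmetic Hodge index form, the
Borel construction, and Witten's deformation of the de Rham complex.
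\end{abstract}

\section{Introduction}

In 1994, Gillet and Soul\'e \cite{GS2} proposed arithmetic analogues of
Grothendieck's hard Lefschetz and Hodge index conjectures. We prove them for
invariant metrics on schemes that have a torus action with finitely many fixed
points.

Some notation is needed first. Let $X$ denote a regular scheme, projective and
flat over $\Z$, of relative dimension $d$. Let $\CH^p(X)$ denote its arithmetic
Chow group with real coefficients \cite{GS1,GS2}, and let
$\deg:\CH^{d+1}(X)\to\R$ denote the arithmetic degree. A hermitian line bundle
$\overline L$ on $X$ has a first Chern class $\hat L\in\CH^1(X)$. The
\emph{height} of a point $q\in X(\Z)$ is $h(q)=\deg(q^*\hat L)$.

\begin{conjecture}\label{conj}
{\rm(\cite{GS2}, \cite[\S5.3]{So})}
Assume that $\overline L$ is arithmetically ample, and let $2p\le d+1$.
\begin{enumerate}
\item {\rm(Hard Lefschetz)} The map
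$\hat L^{d+1-2p}:\CH^p(X)\to\CH^{d+1-p}(X)$ is an isomorphism.
\item {\rm(Hodge index)} If $0\ne x\in\CH^p(X)$ and $\hat L^{d+2-2p}x=0$, then
$(-1)^p\deg(x^2\hat L^{d+1-2p})>0$.
\end{enumerate}
\end{conjecture}

\begin{note}
This is the formulation in \cite[Conjecture~1]{KT}. As in that paper, the
curvature of $\overline L$ is understood to be a K\"ahler form. The only other
consequences of arithmetic ampleness that we use are that $L$ is ample and that
points have nonnegative height.
\end{note}

Here is what is known about Conjecture~\ref{conj}. The Hodge index theorem for
$p=1$ is due to Faltings \cite{Fa} and Hriljac \cite{Hr} when $d=1$, and to
Moriwaki \cite{Mo} in higher dimension. K\"unnemann \cite{Ku} reduced the
conjecture to Arakelov Chow groups and proved it for projective space. For
cellular schemes, such as Grassmannians, (i) and (ii) hold after the metric is
multiplied by a sufficiently small constant \cite{KM,Ta}. The difficulty is to
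dispense with that constant.

Kresch and Tamvakis \cite{KT} did so for the Grassmannian of lines with its
natural metric. They reduced the problem to an inequality for a sum of harmonic
numbers weighted by Racah polynomials. This led them to conjecture that the
values of those polynomials lie in $[-1,1]$, which Caughman and Terada
\cite{CT} proved. The other Grassmannians are left open in \cite{KT}.

Our argument does not use these calculations. It gives the following result.

\begin{theorem}\label{main}
Let $X$ be a connected smooth projective scheme over $\Z$ of relative dimension
$d\ge1$, on which $\Gm$ acts with finitely many fixed points in $X(\C)$. Let
$\overline L$ be an ample equivariant line bundle on $X$, with a smooth
hermitian metric that has positive curvature and is invariant under the unit
circle. Assume that $h(q)\ge0$ for each fixed point $q$. Then statements
{\rm(i)}, {\rm(ii)} of Conjecture~\ref{conj} hold whenever $2p\le d+1$.
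\end{theorem}

The fixed points are automatically defined over $\Z$; see Section 4.

\begin{corollary}\label{cor}
Statements {\rm(i)}, {\rm(ii)} of Conjecture~\ref{conj} hold for every
Grassmannian, with the Pl\"ucker line bundle and its natural metric. They also
hold on each of the following schemes, for every arithmetically ample
$\overline L$ that is invariant under the compact torus:
\begin{itemize}
\item flag schemes $G/P$ of Chevalley groups, and Bott--Samelson schemes;
\item smooth projective toric schemes;
\item wonderful compactifications of split adjoint groups;
\item Hilbert schemes of points on smooth projective toric surfaces.
\end{itemize}
\end{corollary}

We do not prove Conjecture~\ref{conj} for arbitrary non-invariant metrics.
Note~\ref{noninv} describes the non-invariant metrics that our proof does cover.

The proof of Theorem~\ref{main} runs as follows. We define a real number
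$m(X,\hat L)$, the least eigenvalue of a height form on primitive cohomology,
whose positivity implies (i) and (ii). We show that $m$ is a concave function
of the polarization. Next we use the $\Gm$-action to build a bundle
$Y_n\to\PP^n$ with fibre $X$, polarized by a class $\Lambda_n$. Concavity gives
$m(X,\hat L)\ge m(Y_n,\Lambda_n)$. For large $n$ the primitive cohomology of
$Y_n$ concentrates at the fixed points, and the eigenvalues of the height form
approach their heights. The outcome is the inequality
\begin{equation}\label{key}
m(X,\hat L)>\min_q h(q),
\end{equation}
where $q$ runs over the fixed points.

Section 2 defines $m$ and relates it to Conjecture~\ref{conj}. Section 3 proves
that $m$ is monotone and concave. Section 4 constructs $Y_n$ and compares it
with $X$. Section 5 contains three lemmas on localization, which are used in
Section 6 to find the limit of $m(Y_n,\Lambda_n)$. Section 7 completes the proof.
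The appendix has proofs of two known analytic facts.

Throughout, hermitian metrics are invariant under complex conjugation, and
$dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\section{The height form}

In this section and the next, $Y$ denotes a connected smooth projective scheme
over $\Z$ of relative dimension $D$. We assume that $Y$ is \emph{cellular}: it
has a filtration by closed subschemes whose successive differences are affine
spaces over $\Z$. The closures of the cells span the Chow groups and form a basis
of the cohomology. Therefore ${\rm CH}^p(Y)_\R\cong H^{2p}(Y(\C),\R)$.

Let $A^p$ denote the space of real $(p,p)$-forms on $Y(\C)$ on which complex
conjugation acts by $(-1)^p$. A class $x=(Z,g)\in\CH^p(Y)$ has \emph{curvature}
$R(x)=dd^cg+\delta_Z\in A^p$. We call $x$ a \emph{lift} of the form $R(x)$. For
$\eta\in A^{p-1}$ put $\br\eta=(0,2\eta)\in\CH^p(Y)$, and put $\eps=\br1$. Then
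\[
R(\br\eta)=2dd^c\eta,\qquad x\br\eta=\br{R(x)\eta},\qquad
\deg\br\eta=\int_{Y(\C)}\eta,\qquad \eps^2=0 .
\]
The map $\CH^p(Y)\to{\rm CH}^p(Y)_\R$ is onto, and its kernel consists of the
classes $\br\eta$; see \cite{GS1,GS2}.

Call $\Lambda\in\CH^1(Y)$ \emph{K\"ahler} if $\Omega=R(\Lambda)$ is a K\"ahler
form. Fix such a class, and use $\Omega$ to define harmonic forms.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Every closed form in $A^p$ has a lift.
\item A class with zero curvature equals $\br\gamma$ for a unique harmonic form
$\gamma$.
\item The pairing $\deg(xy)$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and the existence in (ii) follow from the remarks above and the
$\partial\bar\partial$-lemma. If $\gamma$ is harmonic and $\br\gamma$ pairs to
zero with every class, then $\gamma=0$ by (i) and Poincar\'e duality. This gives
the uniqueness. It also gives (iii), since a class that pairs to zero with every
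$\br\eta$ has zero curvature.
\end{proof}

When a codimension $p$ is under discussion, we write
\[
k=D+1-2p .
\]

\begin{definition}\label{defm}
For $2p\le D$, let $P^p$ denote the space of harmonic $\alpha\in A^p$ with
$\Omega^k\alpha=0$. For $\alpha\in P^p$ and a lift $x$ of $\alpha$, put
\[
Q(\alpha)=\frac{(-1)^p}{k}\deg(x^2\Lambda^k),\qquad
N(\alpha)=(-1)^p\int\alpha^2\Omega^{k-1}.
\]
We call $Q$ the \emph{height form}. Let $m(Y,\Lambda)$ denote the minimum of
$Q(\alpha)/N(\alpha)$ over all $p$ and all nonzero $\alpha\in P^p$.
\end{definition}

The value $Q(\alpha)$ does not depend on $x$, by Lemma~\ref{basic}(ii) and
$\Omega^k\alpha=0$. Up to a positive factor, $Q$ is the form in
\cite[Theorem~2]{KT}. By the Hodge--Riemann relations, the integrand
$(-1)^p\alpha^2\Omega^{k-1}$ is positive wherever $\alpha\ne0$. Replacing
$\Lambda$ by $\Lambda+c\eps$ replaces $Q$ by $Q+cN$.

One can compute $Q$ from a class whose curvature is not harmonic. Suppose that
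$R(y)=\alpha+e$ with $\alpha\in P^p$ and $e=2dd^c\eta$. Then $y-\br\eta$ lifts
$\alpha$, and so
\begin{equation}\label{energy}
(-1)^pk\,Q(\alpha)=\deg(y^2\Lambda^k)-\int\eta\,e\,\Omega^k .
\end{equation}

The next lemma is due to K\"unnemann. A proof is given in the appendix.

\begin{lemma}\label{exact}{\rm\cite{Ku}}
Let $k\ge0$. Multiplication by $\Omega^k$ is a bijection from $dd^cA^{p-1}$ to
$dd^cA^{D-p}$. If $\eta\in A^{p-1}$, $e=dd^c\eta\neq0$ and $\Omega^{k+1}e=0$,
then $(-1)^p\int\eta\,e\,\Omega^k>0$.
\end{lemma}

\begin{proposition}\label{criterion}
Assume that $m(Y,\Lambda)\ge0$ and $k\ge0$. Then
\begin{equation}\label{HI}
(-1)^p\deg(x^2\Lambda^k)\ge0\qquad
\text{for all $x\in\CH^p(Y)$ with $\Lambda^{k+1}x=0$.}
\end{equation}
If $m(Y,\Lambda)>0$, then the inequality is strict for $x\ne0$, and
$\Lambda^k:\CH^p(Y)\to\CH^{D+1-p}(Y)$ is bijective.
\end{proposition}

\begin{proof}
We have $\CH^p(Y)=\mathcal H^p\oplus\mathcal E^p$, where $\mathcal H^p$ consists
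of the classes with harmonic curvature, and $\mathcal E^p$ consists of the
classes $\br\eta$ with $\eta$ orthogonal to the harmonic forms. The summands are
orthogonal under the pairing, and multiplication by $\Lambda$ respects them. The
map $R$ identifies $\mathcal E^p$ with $dd^cA^{p-1}$. So Lemma~\ref{exact} gives
all the assertions on $\mathcal E^p$.

Let $x\in\mathcal H^p$ with $\Lambda^{k+1}x=0$. By the Lefschetz decomposition,
$R(x)=\alpha_0+\Omega\alpha_1$ with $\alpha_0\in P^p$ and $\alpha_1\in P^{p-1}$;
here $\alpha_0=0$ if $k=0$. Choose a lift $x_1$ of $\alpha_1$, and put
$x_0=x-\Lambda x_1$. Since $\Lambda^{k+1}x=0$, we have
$x_0^2\Lambda^k=x^2\Lambda^k+x_1^2\Lambda^{k+2}$. Hence
\[
(-1)^p\deg(x^2\Lambda^k)=k\,Q(\alpha_0)+(k+2)\,Q(\alpha_1)\ge0 .
\]
Suppose that $m(Y,\Lambda)>0$ and equality holds. Then $R(x)=0$, so $x=\br\gamma$
with $\gamma$ harmonic and $\Omega^{k+1}\gamma=0$. The classical hard Lefschetz
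theorem gives $\gamma=0$. It follows that $\Lambda^k$ is injective on
$\mathcal H^p$. By Lemma~\ref{basic} and Poincar\'e duality, $\mathcal H^p$ and
$\mathcal H^{D+1-p}$ have the same finite dimension.
\end{proof}

\section{The concavity of $m$}

We now vary the polarization along a line. Fix $\ell\in\CH^1(Y)$, and consider
$\Lambda+t\ell$ on the open interval where this class is K\"ahler.

The coefficients of the Laplacian are real analytic in $t$, and its kernel has
constant dimension. So the harmonic projection and the Green operator are
analytic in $t$. By (\ref{energy}), so are $P^p$, $Q$ and $N$. By Rellich's
theorem \cite[Chapter~II]{Ka}, the eigenvalues of $Q$ relative to $N$ are locally
given by finitely many analytic functions, with analytic eigenvectors. The
function $m(Y,\Lambda+t\ell)$ is the minimum of these eigenvalues.

Fix one such eigenvalue $\lambda(t)$, with eigenvector $\alpha(t)\in P^p$. Put
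\[
\Theta(t)=\Lambda+t\ell-\lambda(t)\eps .
\]

\begin{lemma}\label{kernel}
There are lifts $x(t)$ of $\alpha(t)$, smooth in $t$, such that
$\Theta(t)^kx(t)=0$.
\end{lemma}

Smoothness means that $x(t)$ is a linear combination of fixed classes with smooth
coefficients, plus $\br{\eta(t)}$ for a smooth family of forms $\eta(t)$.

\begin{proof}
The Green operator provides a smooth family of lifts $x$. The class $\Theta^kx$
has zero curvature, so it equals $\br\gamma$ with $\gamma\in A^{D-p}$ harmonic.
The height form of $\Theta$ is $Q-\lambda N$, and $\alpha$ lies in its radical.
Therefore $\int\gamma\alpha'=0$ for all $\alpha'\in P^p$. By the Lefschetz
decomposition, $\gamma=\Omega^k\gamma'$ for a unique harmonic
$\gamma'\in A^{p-1}$. Replace $x$ by $x-\br{\gamma'}$.
\end{proof}

We may differentiate the identity in Lemma~\ref{kernel}, by pairing it with fixed
classes and using Lemma~\ref{basic}(iii). With a dot denoting $d/dt$, this gives
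\begin{equation}\label{first}
k\,\Theta^{k-1}\dot\Theta\,x+\Theta^k\dot x=0 .
\end{equation}

\begin{proposition}\label{monotone}
Let $\psi\in A^0$ be nonnegative, and assume that $\Lambda+\br\psi$ is K\"ahler.
Then $m(Y,\Lambda+\br\psi)\ge m(Y,\Lambda)$. The inequality is strict if $\psi>0$
on a dense set.
\end{proposition}

\begin{proof}
Take $\ell=\br\psi$. Multiply (\ref{first}) by $x$ and take degrees to get
\[
\dot\lambda\,N(\alpha)=(-1)^p\int\psi\,\alpha^2R(\Theta)^{k-1}.
\]
Thus each eigenvalue is nondecreasing, and strictly increasing in the second
case.
\end{proof}

\begin{proposition}\label{concave}
The function $t\mapsto m(Y,\Lambda+t\ell)$ is concave.
\end{proposition}

\begin{proof}
A minimum of finitely many analytic functions is piecewise analytic, and its
derivative can only jump downward. So it suffices to show that
$\ddot\lambda\le0$ at each $t$ where $\lambda$ is the least eigenvalue. At such a
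point $m(Y,\Theta)=0$, so (\ref{HI}) holds for $\Theta$ in every codimension.

Put $w=k\dot\Theta x+\Theta\dot x\in\CH^{p+1}(Y)$. By (\ref{first}) and
Lemma~\ref{kernel},
\[
\Theta^{k-1}w=0,\qquad \Theta^{k+1}\dot x=0 .
\]
Put $I=\deg(w^2\Theta^{k-2})$, with $I=0$ if $k=1$, and put
$J=\deg(\dot x^2\Theta^k)$. By (\ref{HI}),
\begin{equation}\label{signs}
(-1)^pI\le0,\qquad (-1)^pJ\ge0 .
\end{equation}
Multiplying (\ref{first}) by $\dot x$ gives
$k\deg(\Theta^{k-1}\dot\Theta x\dot x)=-J$. For $k\geq2$, expanding $w^2$ then
gives $k^2\deg(\Theta^{k-2}\dot\Theta^2x^2)=I+J$.

Now differentiate (\ref{first}), multiply by $x$, and take degrees. The term with
$\ddot x$ vanishes, and $\ddot\Theta=-\ddot\lambda\eps$. We obtain
\[
\frac{k-1}{k}(I+J)-2J-(-1)^pk\,\ddot\lambda\,N(\alpha)=0 .
\]
Thus $k^2\ddot\lambda\,N(\alpha)=(-1)^p\bigl((k-1)I-(k+1)J\bigr)$. This is
nonpositive by (\ref{signs}).
\end{proof}

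\section{Some bundles over projective space}

From now on, $X$ and $\overline L$ are as in Theorem~\ref{main}, except that we
assume nothing about the heights of the fixed points. Put $\omega=R(\hat L)$. The
fixed scheme of $\Gm$ is smooth and proper over $\Z$, with finite generic fibre.
So it is finite \'etale, and by Minkowski's theorem it is a disjoint union of
sections. Let $F\subset X(\Z)$ denote the set of these sections.

We begin with a metric on projective space. Let $H_j=1+\frac12+\dots+\frac1j$ and
$H_0=0$. Give $\C^{n+1}$ the hermitian norm
\[
\|\zeta\|^2=\sum_{j=0}^ne^{-H_j}|\zeta_j|^2 .
\]
Let $U$ denote the unitary group of this norm. Let $\hu\in\CH^1(\PP^n)$ denote
the class of $\mathcal O(1)$ with the induced metric, and let $u=R(\hu)$. These
data are compatible with the inclusions $\PP^0\subset\PP^1\subset\cdots$. On the
unit sphere of $\C^{n+1}$, the logarithm of the squared modulus of an orthonormal
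coordinate has mean $-H_n$. So the section $\zeta_n$ of $\mathcal O(1)$ satisfies
\begin{equation}\label{mean}
\int_{\PP^n(\C)}\log\|\zeta_n\|\;u^n=0 .
\end{equation}

The following is the usual finite approximation to the Borel construction; see
\cite{EG}.

\begin{definition}
Let $Y_n$ denote the quotient of $(\mathbb A^{n+1}\setminus0)\times X$ by the
diagonal action of $\Gm$. A closed invariant subscheme $V\subset X$ gives a
subscheme $V_n\subset Y_n$ in the same way. For $q\in F$ this subscheme is a
section $B_q\cong\PP^n$ of $Y_n\to\PP^n$.

We have $Y_n(\C)=(S\times X(\C))/S^1$, where $S$ is the unit sphere. So
$\overline L$ induces a hermitian line bundle on $Y_n$. Let $\Lambda_n$ denote
its class in $\CH^1(Y_n)$.
\end{definition}

The scheme $Y_n$ is smooth and projective, of relative dimension $D=d+n$. It is a
bundle over $\PP^n$ with fibre $X$, and it is trivial over each standard cell.
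Also $(Y_0,\Lambda_0)=(X,\hat L)$. We write $\hu$ and $u$ for their pullbacks to
$Y_n$. For $q\in F$ there is an integer $\mu_q$, determined by the weight of $L$
at $q$, such that
\begin{equation}\label{restrL}
\Lambda_n|_{B_q}=\mu_q\hu+h(q)\eps .
\end{equation}

The group $U$ acts on $Y_n(\C)$. A form will be called \emph{invariant} if it is
$U$-invariant, and a class will be called \emph{invariant} if its curvature is.
We recall Cartan's description of the invariant forms \cite[Chapter~7]{BGV}. The
standard connection on $S\to\PP^n(\C)$ splits the tangent bundle of $Y_n(\C)$
into two complex subbundles. The $U(n)$-invariant forms on a tangent space of
$\PP^n(\C)$ are the polynomials in $u$. Therefore the invariant forms on
$Y_n(\C)$ are the expressions
\[
\varphi=\sum_{j=0}^n\varphi_ju^j,\qquad
\varphi_j\text{ an $S^1$-invariant form on $X(\C)$.}
\]
On these the exterior derivative is $d_X-u\,\iota_\xi$, where $\xi$ is a suitably
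normalized generator of the circle action. Restriction to a smaller $Y_n$ is
truncation. The integral of $\varphi$ over $V_n(\C)$ is
$\int_{V(\C)}\varphi_n$.

In particular, the curvature of $\Lambda_n$ is
\[
\Omega=\omega+\mu u,\qquad\text{where } d\mu=\iota_\xi\omega
\text{ and } \mu(q)=\mu_q .
\]
Twisting the linearization of $L$ by a character adds an integer to the moment
map $\mu$. We do this once and for all so that $\mu>0$. Then $\Lambda_n$ is
K\"ahler.

Next we recall the Bia\l ynicki-Birula decomposition, which is valid over $\Z$
\cite{BB,He}. For $q\in F$, the points $x$ with $\lim_{t\to0}tx=q$ form a locally
closed subscheme $C_q$, isomorphic to an affine space over $\Z$. These cells
partition $X$. Let $Z_q$ denote the closure of $C_q$, and let $p(q)$ denote its
codimension. An equivariant projective embedding by a power of $L$ shows that
\begin{equation}\label{closure}
Z_q\setminus C_q\subset\bigcup_{\mu_r<\mu_q}C_r .
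\end{equation}
The function $\mu(tx)$ increases strictly as $t\downarrow0$, unless $x$ is fixed.
So $\mu<\mu_q$ on $Z_q(\C)\setminus\{q\}$.

By (\ref{closure}), both $X$ and $Y_n$ are cellular. The classes $u^j[(Z_q)_n]$,
for $q\in F$ and $0\le j\le n$, form a basis of the cohomology of $Y_n(\C)$.

We will use the pairing $\deg(y\,|\,V)$ between arithmetic classes and cycles
from \cite[\S2.3]{BGS}. It equals $\deg(y|_V)$ when $V$ is regular and flat over
$\Z$. When $V$ lies over a prime $\wp$, it is $\log\wp$ times the ordinary degree.
If $V$ is integral and $s$ is a nonzero rational section on $V$ of a hermitian
line bundle $\overline M$, then
\begin{equation}\label{PL}
\deg(y\hat M\,|\,V)=\deg(y\,|\operatorname{div}s)-\int_{V(\C)}\log\|s\|\,R(y).
\end{equation}

\begin{lemma}\label{tower}
\begin{enumerate}
\item We have $\hu^{n+1}=0$ on $\PP^n$, and hence on $Y_n$.
\item If $y\in\CH^{d+1}(Y_n)$ is invariant, then $\deg(y\hu^n)=\deg(y|_X)$.
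\item Let $p\le d\le n$. Each invariant $x\in\CH^p(Y_d)$ extends uniquely to an
invariant class on $Y_n$, whose curvature is the same polynomial in $u$. The
extension restricts on $B_q$ to $a\hu^p+a'\eps\hu^{p-1}$, where $a,a'$ do not
depend on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), apply (\ref{PL}) with $s=\zeta_n$ and use induction on $n$. An
invariant form of top degree pushes forward to a multiple of $u^n$, so the
integral vanishes by (\ref{mean}). In (i) we also use the fact that $\deg$ is
injective on $\CH^{n+1}(\PP^n)$.

For (iii), the equation $dR(x)=0$ involves only the powers $u^j$ with $j\le p$.
So $R(x)$ extends uniquely to a closed invariant form on $Y_n(\C)$. Restriction
from $Y_n$ to $Y_d$ is bijective on $H^{2p-2}$, so the first assertion follows
from Lemma~\ref{basic}. The same lemma, applied to $\PP^n$, gives the expression
on $B_q$. Its coefficients can be read off on $\PP^d$.
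\end{proof}

\begin{proposition}\label{compare}
For all $n$ we have $m(Y_n,\Lambda_n)\le m(X,\hat L)$.
\end{proposition}

\begin{proof}
For $b\ge0$ the class $\Lambda_n+b\hu$ is K\"ahler. By
Proposition~\ref{concave}, the function $f(b)=m(Y_n,\Lambda_n+b\hu)$ is concave.
We will show that
\begin{equation}\label{adiabatic}
\lim_{b\to\infty}f(b)=m(X\times\PP^n,\hat L+\hu)\le m(X,\hat L).
\end{equation}
A concave function on $[0,\infty)$ with a finite limit is nondecreasing, so this
suffices.

Put $\kappa=1/b$, $v=bu$ and $\hat v=b\hu$, and write invariant forms as
polynomials in $v$. The differential becomes $d_X-\kappa v\iota_\xi$. The
K\"ahler form becomes $\omega+(1+\kappa\mu)v$. The functional
$b^{-n}\int_{Y_n(\C)}$ integrates the coefficient of $v^n$ over $X(\C)$. At
$\kappa=0$ these formulas describe the $S^1\times U$-invariant forms on
$X(\C)\times\PP^n(\C)$.

Thus the Laplacians give a family of elliptic operators on $X(\C)$ that is smooth
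at $\kappa=0$ and commutes with $S^1$. Harmonic forms are invariant, so the
kernels on $S^1$-invariant sections all have dimension $(n+1)|F|$. Hence the
harmonic projection and the Green operator on invariant forms are continuous at
$\kappa=0$.

Choose invariant classes $x_q$ whose curvatures represent $[(Z_q)_n]$. The
curvatures of the classes $x_q\hat v^j$ give a basis of cohomology. They converge
to the curvatures of the classes $(x_q|_X)\hu^j$ on $X\times\PP^n$, which give a
basis there. Let $y$ be a monomial in $\Lambda_n$ and the $x_q$, of codimension
$D+1-j$. By Lemma~\ref{tower}(i),(ii), the number $b^{-n}\deg(y\hat v^j)$ tends
to $\deg(y|_X)$ if $j=n$, and to $0$ otherwise. This limit is the degree of
$(y|_X)\hu^j$ on $X\times\PP^n$.

In these bases the primitive subspaces converge, because they are the kernels of
a continuous family of surjective maps. By (\ref{energy}), the forms $b^{-n}Q$
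and $b^{-n}N$ converge to the forms $Q$ and $N$ of $X\times\PP^n$. This proves
the equality in (\ref{adiabatic}).

Finally, let $\alpha\in P^p$ on $X$, and put $k=d+1-2p$. The pullback of $\alpha$
to $X\times\PP^n$ is harmonic and primitive. By Lemma~\ref{tower}(i), pulling
back multiplies $Q(\alpha)$ by $\frac{k}{k+n}\binom{k+n}{n}$, and multiplies
$N(\alpha)$ by $\binom{k+n-1}{n}$. These factors are equal, which proves the
inequality in (\ref{adiabatic}).
\end{proof}

\section{Localization at the fixed points}

Our next task is to understand $Y_n$ for large $n$. The letters $C,c$ denote
positive constants that do not depend on $n$ and may change from line to line.
For an invariant form $\varphi=\sum\varphi_ju^j$, put
\[
\varphi[n]=\sum_jn^j\varphi_j .
\]
This is a form of mixed degree on $X(\C)$. The binomial theorem gives the
pointwise bound
\begin{equation}\label{power}
\bigl|\Omega^j[n]\bigr|\le C\,n^j\mu^j\qquad(0\le j\le2n).
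\end{equation}

The first lemma is a crude substitute for the arithmetic residue formula of
K\"ohler and Roessler \cite{KR}.

\begin{lemma}\label{residue}
There are nonzero constants $c_q$ $(q\in F)$ and finitely many pairs $(V,f)$ with
the following properties. Each $V$ is a closed $\C^*$-invariant subvariety of
$X(\C)$ of pure dimension. Each $f$ is an $S^1$-invariant function that lies in
$L^\rho(V)$ for all $\rho<\infty$. For all $n$, all $j\ge d+1$ and all
$y\in\CH^{D+1-j}(Y_n)$,
\begin{equation}\label{res1}
\deg(y\Lambda_n^j)=\sum_{q\in F}c_q\deg\bigl(y\Lambda_n^{j-d}\,\big|\,B_q\bigr)
+\sum_{(V,f)}\int_{V_n}f\,R(y)\,\Omega^{j-1-d+\dim V}.
\end{equation}
In particular, for closed $\beta\in A^{D-j}$,
\begin{equation}\label{res2}
\int_{Y_n(\C)}\beta\,\Omega^j=\sum_{q\in F}c_q\int_{B_q(\C)}\beta\,\Omega^{j-d}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V\subset X$ be a closed invariant integral subscheme that is not contained
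in the fixed scheme. Since $L$ is ample, some power of $L|_V$ has nonzero
eigensections $s_0,s_1$ with distinct weights $e_0,e_1$. Then
$s=s_0^{e_1}s_1^{-e_0}$ is an invariant rational section of $L^a|_V$ for some
$a\ne0$. It induces a rational section on $V_n$, with norm $\|s\|$ and divisor
$(\operatorname{div}s)_n$. By (\ref{PL}),
\[
a\deg(y'\Lambda_n\,|\,V_n)=\deg\bigl(y'\,\big|\,(\operatorname{div}s)_n\bigr)
-\int_{V_n(\C)}\log\|s\|\,R(y').
\]
The components of $\operatorname{div}s$ are invariant. The function $\log\|s\|$
lies in every $L^\rho$, as one sees on a resolution of $V(\C)$.

Start with $V=X$ and iterate. Each branch of the process stops either after $d$
steps at a section $q\in F$, or after $d+1$ steps at the reduction of some $q$
modulo a prime $\wp$. In the second case the contribution is a multiple of
$\log\wp\int_{B_q(\C)}R(y)\Omega^{j-1-d}$. This has the required shape, with
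$V=\{q\}$ and $f$ constant. None of the choices depend on $n$, $j$ or $y$, so
(\ref{res1}) is proved.

Taking $y=\br\beta$ gives (\ref{res2}). When $\beta$ represents $[B_q]$, the left
side of (\ref{res2}) is $\mu_q^n$, and only the term $q$ survives on the right.
So $c_q\ne0$.
\end{proof}

The second lemma rests on Witten's analysis of the operator $d_X-s\iota_\xi$
\cite{Wi}, in the form given in Lemma~\ref{witten}. Here $\|\cdot\|$ denotes the
$L^2$ norm defined by $\Omega$, and $\|\cdot\|_X$ denotes the $L^2$ norm defined
by $\omega$.

\begin{lemma}\label{gap}
Assume that $n$ is large and $D$ is even.
\begin{enumerate}
\item Each invariant form $\varphi$ of degree $D-1$ or $D$ satisfies
$c\|\varphi\|^2\le n^{-n}\|\varphi[n]\|_X^2\le C\|\varphi\|^2$.
\item If $\eta\in A^{D/2-1}$ and $e=2dd^c\eta$ is invariant, then
$\bigl|\int\eta\,e\,\Omega\bigr|\le C\|e\|^2$.
\end{enumerate}
\end{lemma}

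\begin{proof}
The K\"ahler form is $\omega$ in the vertical directions and $\mu u$ in the
horizontal directions. Therefore
\[
\|\varphi\|^2=\sum_j\frac{j!}{(n-j)!}\int_{X(\C)}|\varphi_j|^2\mu^{n-2j}\,
\frac{\omega^d}{d!}.
\]
In degrees $D-1$ and $D$, only the indices with $|2j-n|\le d+1$ occur. For these,
$\mu^{n-2j}j!/(n-j)!$ lies between $cn^{2j-n}$ and $Cn^{2j-n}$. This proves (i).

The map $\varphi\mapsto\varphi[n]$ identifies the invariant forms of degree $D$
with the even $S^1$-invariant forms on $X(\C)$, and those of degree $D\pm1$ with
the odd ones. It turns $d$ into $d_X-n\iota_\xi$. So the even cohomology of this
operator is $H^D(Y_n(\C),\R)$, which has dimension $|F|$. By Lemma~\ref{witten}
and (i), each exact invariant $D$-form $e$ has a primitive of squared norm at
most $(C/n)\|e\|^2$. Hence the eigenvalues of the Laplacian on such forms are at
least $cn$.

Let $\mathcal G$ denote the Green operator. By the K\"ahler identities, a fixed
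constant multiple $\eta'$ of $\bar\partial^*\partial^*\mathcal G^2e$ satisfies
\[
2dd^c\eta'=e,\qquad \|\eta'\|\le C\|\mathcal Ge\|\le(C/n)\|e\| .
\]
By Stokes' theorem, $\int\eta\,e\,\Omega=\int\eta'e\,\Omega$. Since
$\|\Omega e\|\le D\|e\|$, part (ii) follows.
\end{proof}

The third lemma provides an arithmetic class for each fixed point. It is here
that the integral structure of the cells is used.

\begin{lemma}\label{thom}
For $q\in F$ and large $n$, there is an invariant class $x_q\in\CH^{p(q)}(Y_n)$
with the following properties.
\begin{enumerate}
\item The form $R(x_q)$ represents $[(Z_q)_n]$.
\item For $r\in F$ we have
$x_q|_{B_r}=a_{qr}\hu^{p(q)}+a'_{qr}\eps\hu^{p(q)-1}$, where $a_{qr}$ does not
depend on $n$, $a_{qq}\ne0$, and $a'_{qr}=O(\log n)$. If $r\ne q$ and
$\mu_r\ge\mu_q$, then $a_{qr}=a'_{qr}=0$.
\item At every point of $X(\C)$,
\[
(\mu/\mu_q)^{n/2}\,\bigl|R(x_q)[n]\bigr|\le
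C\,n^{p(q)}\exp\bigl(-cn\dist(\cdot,q)^2\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=p(q)$. If $p=0$, take $x_q=1$; then (iii) holds because $q$ is the
unique maximum of $\mu$ and is nondegenerate. Assume that $p\ge1$. By
Lemma~\ref{tower}(iii), it suffices to construct $x_q$ on $Y_d$, as a class that
depends on the parameter $n$. We regard $S^1$-invariant functions and subsets of
$X(\C)$ as functions and subsets of $Y_d(\C)$.

\emph{A box around $q$.} Choose local coordinates $(z,w)\in\C^p\times\C^{d-p}$
at $q$ that are eigenfunctions defined over $\mathbb Q$, such that $Z_q=\{z=0\}$
near $q$. The Hessian of $\mu$ is negative definite along $Z_q$. So near $q$,
\begin{equation}\label{morse}
\mu\le\mu_q+C|z|^2-c|w|^2 .
\end{equation}
For small $\delta,\delta'$ put
\[
W=\{\max_i|z_i|<2\delta',\ |w|<2\delta\},\qquad W'=W\cap\{|w|<\delta\}.
\]
We take $\delta'$ so small compared with $\delta$ that $\mu<\mu_q$ on
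$\overline W\cap\{|w|\ge\delta\}$.

Choose an $S^1$-invariant smooth function $\chi$ that equals $1$ near $Z_q(\C)$.
We take its support so close to $Z_q(\C)$ that $\max_i|z_i|\le\delta'$ on
$\operatorname{supp}\chi\cap W$, and $\mu<\mu_q$ on
$\operatorname{supp}\chi\setminus W'$. Also choose a smooth function $\psi$ of
$|w|$ that equals $1$ for $|w|\le\delta$ and vanishes for $|w|\geq3\delta/2$.

\emph{A local model.} Fix a smooth function $\theta$ on $(0,\infty)$ with
$\theta(s)=-\log s$ near $0$ and $\theta(s)=0$ for $s\ge1$. On $W\subset Y_d(\C)$,
the coordinate $z_i$ defines a holomorphic section of a nonzero power of
$\mathcal O(1)$, with norm $|z_i|$. For $t\ge t_0=(\delta')^{-2}$ put
\[
g_{i,t}=\theta(t|z_i|^2),\qquad \tau_{i,t}=dd^cg_{i,t}+\delta_{z_i=0},\qquad
\tau_t=\tau_{1,t}\cdots\tau_{p,t}.
\]
The form $\tau_{i,t}$ is smooth, closed, invariant, and supported where
$|z_i|^2\le1/t$. As a polynomial in $u$, its constant term is $O(t)$ and its
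linear coefficient is $O(1)$. On $B_q$ it is a nonzero multiple of $u$ that does
not depend on $t$. We have $\tau_t-\tau_{t_0}=dd^c\eta_t$, where
\[
\eta_t=\sum_i(g_{i,t}-g_{i,t_0})\prod_{j<i}\tau_{j,t}\prod_{j>i}\tau_{j,t_0}.
\]
The form $\eta_t$ is smooth and supported where $\max_i|z_i|\le\delta'$. Its
$C^2$ norm grows at most polynomially in $t$, and its restriction to $B_q$ is
$O(\log t)\,u^{p-1}$. Also, the current
\[
g'=\sum_ig_{i,t_0}\,\tau_{1,t_0}\cdots\tau_{i-1,t_0}\,
\delta_{z_{i+1}=\dots=z_p=0}
\]
is supported where $\max_i|z_i|\le\delta'$, and satisfies
$dd^cg'+\delta_{z=0}=\tau_{t_0}$.

\emph{Gluing.} By \cite[\S1.3]{GS1}, the cycle $(Z_q)_d$ has a Green current $g$
that is smooth off the cycle. After averaging, we may assume that $g$ is
invariant. Put $x^0=((Z_q)_d,\chi g)$. On $W$ we have
\[
\tau_{t_0}-R(x^0)=dd^c(g'-\chi g).
\]
Let $\Phi$ denote the family of closed subsets of $W$ that meet $\{|w|\le\rho\}$
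in a compact set for each $\rho<2\delta$. This family is paracompactifying, and
it contains the support of $g'-\chi g$.

The complexes of forms and of currents that compute Bott--Chern cohomology are
quasi-isomorphic complexes of fine sheaves \cite[\S4]{Sc}. So they have the same
cohomology with supports in $\Phi$. Therefore $\tau_{t_0}-R(x^0)=dd^c\eta^0$ for
a smooth form $\eta^0$ with support in $\Phi$. We average $\eta^0$ over $U$, and
take all of these data compatible with complex conjugation. Define
\[
x_q=x^0+\bigl(0,\ \psi\,(\eta^0+\eta_n)\bigr).
\]

\emph{Verification.} Property (i) is clear. Suppose that $r\ne q$ and
$\mu_r\ge\mu_q$. By (\ref{closure}), the schemes $(Z_q)_d$ and $B_r$ are disjoint
over $\Z$. The Green current of $x_q$ vanishes near $B_r(\C)$. So $x_q|_{B_r}=0$.
The rest of (ii) follows from the properties of $\tau_n$ and $\eta_n$, since
$\psi\eta_n$ is the only term that depends on $n$.

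On $W'$ we have $R(x_q)=\tau_n$. There $|\tau_n[n]|\le Cn^p$, and $|z|^2\le C/n$
on the support of $\tau_n$. So (iii) holds on $W'$ by (\ref{morse}). Outside
$W'$, the form $R(x_q)[n]$ grows at most polynomially in $n$, and it is supported
in a fixed compact set on which $\mu<\mu_q$. So the left side of (iii) is
$O(e^{-cn})$ there.
\end{proof}

\section{The limit of $m(Y_n,\Lambda_n)$}

In this section $n$ tends to infinity with $D=n+d$ even. From the basis of
cohomology in Section 4, we find that on $Y_n$
\begin{equation}\label{dimP}
\dim P^p=\bigl|\{q\in F:p(q)=p\}\bigr| .
\end{equation}
So only the codimensions $p\le d$ occur. Fix one of them, and write
$k=D+1-2p=2l+1$.

\begin{definition}
For $q\in F$ with $p(q)\le p$, put
\[
y_q=\mu_q^{-n/2}\,\hu^{p-p(q)}x_q\in\CH^p(Y_n),\qquad
\nu_q=c_q\,a_{qq}^2\,\mu_q^{-2p}.
\]
\end{definition}

The forms $R(y_q)$ give a basis of $H^{2p}(Y_n(\C),\R)$. The numbers $\nu_q$ are
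nonzero and do not depend on $n$. By Lemma~\ref{thom}(iii),
\begin{equation}\label{gauss}
\mu^{n/2}\bigl|R(y_q)[n]\bigr|\le C\,n^p\exp\bigl(-cn\dist(\cdot,q)^2\bigr).
\end{equation}

\begin{lemma}\label{gram}
For $q,r\in F$ with $p(q),p(r)\le p$, we have
\begin{enumerate}
\item $\int R(y_q)R(y_r)\,\Omega^{k-1}=\delta_{qr}\nu_q+o(1)$;
\item $\deg(y_qy_r\Lambda_n^k)=\delta_{qr}\,k\,h(q)\nu_q+O(\sqrt n)$;
\item $\|\Omega^lR(y_q)\|=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (\ref{res2}), the integral equals
\begin{equation}\label{sum}
(\mu_q\mu_r)^{-n/2}\sum_{s\in F}c_s\,a_{qs}a_{rs}\,\mu_s^{n-2p}.
\end{equation}
The term with $s=q=r$ is $\nu_q$. By Lemma~\ref{thom}(ii), every other nonzero
term has $\mu_s^2<\mu_q\mu_r$, and so is exponentially small.

(ii) We apply (\ref{res1}). By (\ref{restrL}) and Lemma~\ref{tower}(i), the fixed
point $s$ contributes
\[
c_s(\mu_q\mu_r)^{-n/2}\mu_s^{n-2p}
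\Bigl((k-d)\,h(s)\,a_{qs}a_{rs}+\mu_s\bigl(a_{qs}a'_{rs}+a'_{qs}a_{rs}\bigr)\Bigr).
\]
This is $k\,h(q)\nu_q+O(\log n)$ if $s=q=r$. Otherwise it is exponentially small,
as in (i).

Next consider a pair $(V,f)$, and put $v=\dim V$. The integral of an invariant
form $\varphi$ of top degree over $V_n$ is $n^{-n}\int_V\varphi[n]$. So by
(\ref{power}) and (\ref{gauss}), the contribution of the pair has absolute value
at most
\[
C\,n^v\int_V|f|\exp\bigl(-cn\dist(\cdot,q)^2\bigr)\,\omega^v .
\]
The part of $V$ within distance $\rho$ of $q$ has volume at most $C\rho^{2v}$, by
Lelong's monotonicity theorem. Hence the exponential factor has integral
$O(n^{-v})$. H\"older's inequality, with $f\in L^{2d}(V)$, now bounds the
contribution by $Cn^{v/(2d)}\le C\sqrt n$.

(iii) We have $2l+2p=n+d$. By Lemma~\ref{gap}(i), (\ref{power}) and
(\ref{gauss}),
\[
\|\Omega^lR(y_q)\|^2\le
C\,n^d\int_{X(\C)}\exp\bigl(-cn\dist(\cdot,q)^2\bigr)\,\omega^d\le C.\qedhere
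\]
\end{proof}

\begin{proposition}\label{limit}
As $n\to\infty$ with $n+d$ even, $m(Y_n,\Lambda_n)$ tends to $\min_{q\in F}h(q)$.
\end{proposition}

\begin{proof}
Let $\alpha\in P^p$. There is a unique vector $t=(t_q)$ such that the curvature
of $y=\sum t_qy_q$ is cohomologous to $\alpha$. Write $R(y)=\alpha+e$ with
$e=2dd^c\eta$. The estimates below are uniform in $\alpha$.

Suppose that $p(r)<p$. Since $\Omega^k\alpha=0$, we have
\[
\mu_r^{-n/2}\int R(y)\,u^{p-1-p(r)}R(x_r)\,\Omega^k=0 .
\]
Evaluating this as in (\ref{sum}) gives $t_r\nu_r\mu_r+o(|t|)=0$. Therefore
\begin{equation}\label{small}
t_r=o(|t|)\qquad\text{whenever }p(r)<p .
\end{equation}

Next we bound the last term of (\ref{energy}). The form $\Omega^le$ is invariant,
and it is the exact part of $\Omega^lR(y)$. By Lemma~\ref{gap}(ii) and
Lemma~\ref{gram}(iii),
\[
\Bigl|\int\eta\,e\,\Omega^k\Bigr|
=\Bigl|\int(\Omega^l\eta)(\Omega^le)\,\Omega\Bigr|
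\le C\|\Omega^lR(y)\|^2\le C|t|^2 .
\]
Now divide (\ref{energy}) by $k$, which is asymptotic to $n$. Using
(\ref{small}) and Lemma~\ref{gram}(i),(ii), we obtain
\[
Q(\alpha)=\sum_{p(q)=p}h(q)\,(-1)^p\nu_q\,t_q^2+o(|t|^2),\qquad
N(\alpha)=\sum_{p(q)=p}(-1)^p\nu_q\,t_q^2+o(|t|^2).
\]
For large $n$, the map $\alpha\mapsto(t_q)_{p(q)=p}$ is injective by
(\ref{small}), and therefore bijective by (\ref{dimP}). Since $N$ is positive
definite and $\nu_q\ne0$, it follows that $(-1)^p\nu_q>0$ whenever $p(q)=p$. So
the eigenvalues of $Q$ relative to $N$ on $P^p$ converge to the heights $h(q)$
with $p(q)=p$. Taking the minimum over $p$ gives the result.
\end{proof}

\section{Proof of the arithmetic standard conjectures}

All the ingredients of the main theorem are now in place.

\begin{proposition}\label{final}
We have $m(X,\hat L)>\min_{q\in F}h(q)$.
\end{proposition}

\begin{proof}
Propositions~\ref{compare} and \ref{limit} give the weak inequality, for every
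invariant metric of positive curvature. Put $\psi=\delta|\xi|^2$ with $\delta>0$
small. This function is invariant, and it vanishes exactly at the fixed points.
Multiplying the metric of $\overline L$ by $e^\psi$ gives an invariant metric of
positive curvature, with class $\hat L-\br\psi$. The heights of the fixed points
do not change. So by Proposition~\ref{monotone},
\[
m(X,\hat L)>m(X,\hat L-\br\psi)\ge\min_{q\in F}h(q).\qedhere
\]
\end{proof}

This is inequality (\ref{key}). Together with Proposition~\ref{criterion}, it
proves Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{cor}]
Each scheme in the statement is smooth and projective over $\Z$, and carries an
action of a split torus with finitely many fixed points. A general one-parameter
subgroup has the same fixed points, so Theorem~\ref{main} applies. On a
Grassmannian the fixed points are the coordinate subspaces. Their primitive
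Pl\"ucker vectors have norm $1$, so their heights are $0$.
\end{proof}

\begin{note}\label{noninv}
Let $\overline L=(L,\|\cdot\|)$ be as in Theorem~\ref{main}. By
Proposition~\ref{monotone}, the conclusion also holds for every metric
$\|\cdot\|'\le\|\cdot\|$ on $L$ with positive curvature, invariant or not.
\end{note}

\section{Appendix}

We supply proofs of the two known facts that were used above.

\begin{proof}[Proof of Lemma~\ref{exact}]
Let $E^{a,b}$ denote the space of $\partial\bar\partial$-exact $(a,b)$-forms, and
put $r=a+b\le D+1$. We claim that
\[
\Omega^{D+1-r}:E^{a,b}\to E^{D+1-b,\,D+1-a}
\]
is bijective. We may assume that $r\le D$. Let $\Omega^*$ denote the adjoint of
multiplication by $\Omega$. By the K\"ahler identities, each $e\in E^{a,b}$ is a
fixed constant times $\mathcal G\,dd^c\,\Omega^*e$. The pointwise operators
$\Omega^*$ and $\Omega^{D+1-r}$ have the same kernel on $r$-forms. So our map has
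a continuous left inverse.

The operator $\partial\bar\partial*$ commutes with the Laplacian, and it injects
each of the two spaces into the other. So their eigenspaces have equal
dimensions. Hence the left inverse is also a right inverse on eigenforms, and by
continuity on all forms. This proves the claim. The case $a=b=p$ is the first
assertion of the lemma.

For the second assertion, note that $\Omega^{k+1}\partial\eta$ is
$\partial$-exact and $\bar\partial$-closed, so it is $\partial\bar\partial$-exact.
By the claim, there is $\sigma\in E^{p,p-1}$ such that
$\varphi=\partial\eta-\sigma$ is primitive. We have $\varphi\ne0$, since
$e\neq0$. By Stokes' theorem,
\[
\int\eta\,e\,\Omega^k=-\frac{i}{2\pi}\int\varphi\,\bar\varphi\,\Omega^k .
\]
By the pointwise Hodge--Riemann relations in bidegree $(p,p-1)$, the right side
has sign $(-1)^p$.
\end{proof}

\begin{lemma}\label{witten}{\rm(\cite{Wi}, \cite[Chapter~4]{Zh})}
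Let $d_s=d_X-s\iota_\xi$ act on the $S^1$-invariant forms on $X(\C)$. Suppose
that $s$ is large and that the cohomology of $d_s$ has dimension at least $|F|$.
Then each $d_s$-exact form $e$ equals $d_s\varphi$ for some $\varphi$ with
$\|\varphi\|_X^2\le(C/s)\|e\|_X^2$. Here $C$ does not depend on $s$.
\end{lemma}

\begin{proof}
The assertion does not depend on the Riemannian metric. So we may use an
invariant metric that is flat in linear coordinates near each fixed point. On all
forms we have
\[
(d_s+d_s^*)^2=\Delta+s^2|\xi|^2+sA,
\]
where $A$ is a fixed bundle endomorphism.

Near a fixed point, $\xi(x)=Bx$ for an invertible matrix $B$. There $A$ is
constant, and its least eigenvalue is $-\operatorname{tr}|B|$, with multiplicity
one. On Euclidean space, the least eigenvalue of the scalar oscillator
$\Delta+s^2|Bx|^2$ is $s\operatorname{tr}|B|$, also with multiplicity one. So the
model operator has a one-dimensional kernel, and by scaling the rest of its
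spectrum lies in $[cs,\infty)$. Away from the fixed points,
$s^2|\xi|^2+sA\ge cs$ for large $s$.

Localizing by a fixed quadratic partition of unity changes the quadratic form by
a bounded amount. By the min-max principle, $(d_s+d_s^*)^2$ therefore has at most
$|F|$ eigenvalues below $cs$. On invariant forms its kernel is isomorphic to the
cohomology of $d_s$. So all its nonzero eigenvalues are at least $cs$. Take for
$\varphi$ the primitive of least norm.
\end{proof}

\end{document}
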